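\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\sF}{\mathsf F}
\newcommand{\sB}{\mathsf B}
\newcommand{\sU}{\mathsf U}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\dep}{depth}

\title{Zones of Convex Curves in Arrangements of Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For arrangements of $n$ lines or segments in the plane, we prove two linear bounds.
(1) The cells of a line arrangement that meet a convex curve have $O(n)$ edges in total, with a constant independent of the curve. The previous bound was $O(n\alpha(n))$, where $\alpha$ is the inverse Ackermann function, and linearity was open even for a circle.
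(2) If the endpoints of the segments lie on a convex curve, then their unbounded face and their lower envelope have $O(n)$ vertices. This answers a question of Sharir and Agarwal.
\end{abstract}

\noindent\textbf{Key words.} line arrangements, zone theorem, convex curves, lower envelopes, Davenport--Schinzel sequences

\smallskip
\noindent\textbf{AMS subject classifications.} 52C30, 52C45, 68U05

\section{Introduction}\label{sec:intro}
The zone of a curve in an arrangement of lines is the set of cells that the curve meets. Two questions about convex curves have been open since the 1990s.

\begin{question}\label{q1}
Does the zone of a convex curve in an arrangement of $n$ lines always have $O(n)$ edges?
\end{question}

\begin{question}\label{q2}
In particular, does the lower envelope of $n$ segments have $O(n)$ vertices if all their endpoints lie on a convex curve?
\end{question}

The motivation is the zone theorem \cite{CGL,EOS}, which says that the zone of a line has $O(n)$ edges, and which underlies the optimal incremental construction of arrangements. For a convex curve, Edelsbrunner, Guibas, Pach, Pollack, Seidel and Sharir \cite{EGPPSS} proved the bound $O(n\alpha(n))$. They encoded the zone by a Davenport--Schinzel sequence of order $3$, and such sequences have maximum length $\Theta(n\alpha(n))$ \cite{HS}. Bern, Eppstein, Plassmann and Yao \cite{BEPY} studied convex polygons, for which their general bound also contains an inverse Ackermann factor. The part of the zone outside the curve is known to be linear, so the difficulty lies inside. Question \ref{q2} was raised by Sharir and Agarwal \cite[p.~112]{SA}.

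The closest earlier work is that of Nivasch \cite{Niv}, who conjectured the linear bound for a circle. He showed that certain configurations of chords of a circle are impossible, and that one of the Hart--Sharir sequences therefore never occurs in its zone. This excludes the standard superlinear construction, but it does not lower the upper bound. As far as we know, $O(n\alpha(n))$ has remained the best bound even for a circle.

We answer both questions affirmatively.
\begin{itemize}
\item[\textbf{(1)}] The zone of any convex curve has at most $Cn$ edges, where $C$ is an absolute constant (Theorem \ref{thm:main}).
\item[\textbf{(2)}] If $n$ segments have their endpoints on a convex curve, then at most $Cn$ of their crossings lie on the unbounded face (Corollary \ref{cry:segments}).
\item[\textbf{(3)}] The zone of a real algebraic curve of bounded degree has $O(n)$ edges (Corollary \ref{cry:algebraic}).
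\end{itemize}

Our setup loosely resembles an idea used by Tang and Zhang \cite{TZ} to count stable steady states of reaction networks. They restrict linear forms to a one-dimensional set, and they perturb multiple roots into simple ones without lowering the count. They then read off the answer from one sign, taken at the left endpoint of an interval on which the forms are positive. Here we restrict the equations of the lines to the curve and perturb in the same spirit. Our basic inequality (Lemma \ref{lm:sign}) is again a sign at such an endpoint. No theorem of \cite{TZ} is needed, and the counting arguments below have no counterpart there.

When the chords behave like rays leaving a flat curve, the sign condition forces the gaps between their left endpoints to shrink geometrically. A statement of this type for ``wide sets'' of chords of a parabola is due to Nivasch \cite[Section 2]{Niv}. We turn this shrinking into a linear bound, and we reduce every convex curve to that situation by at most three changes of coordinates. Three standard tools are used: randomly shifted dyadic grids \cite{Arora}, heavy paths \cite{ST}, and long paths \cite{BF}.

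Section \ref{sec:back} fixes the terminology, and Section \ref{sec:main} states the results. Section \ref{sec:dyadic} contains three lemmas on dyadic intervals. In Section \ref{sec:systems}, we reduce the problem to counting which chords are visible from which points of the curve. Section \ref{sec:rays} treats the ray-like case, and Section \ref{sec:linear} completes the proofs. Some remaining problems are listed in Section \ref{sec:dis}.

\section{Background}\label{sec:back}
\subsection{Arrangements and zones}
A set $\mathcal L$ of $n$ lines divides the plane into open convex \emph{cells}. A \emph{convex curve} is a subset of the boundary of a planar convex set. The \emph{zone} of a curve $\gamma$ is the set of cells that meet $\gamma$. Its \emph{complexity} $z(\gamma,\mathcal L)$ is the sum of the numbers of edges of these cells. See \cite{SA} for further background.

\begin{conjecture}[see {\cite[Conjecture 1.1]{Niv}}]\label{conj}
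If $\gamma$ is a circle, then $z(\gamma,\mathcal L)=O(n)$.
\end{conjecture}

\subsection{Chords and witnesses}
We use coordinates $(\xi,\eta)$. An \emph{arc} $\Gamma$ is the graph $\eta=f(\xi)$ of a strictly convex $C^1$ function on an open interval. Its points are ordered from left to right. A \emph{gauge} is a continuous, strictly increasing real function on $\Gamma$. The abscissa $\xi$ and the tangent slope $t=f'$ are gauges.

A \emph{chord} $c$ is the segment joining two points $a_c<b_c$ of $\Gamma$. It \emph{spans} a point $x\in\Gamma$ if $a_c<x<b_c$. If $a_c<a_d$, then $c$ is \emph{older} than $d$, and $d$ is \emph{newer} than $c$.

\begin{definition}\label{def:system}
A \emph{visibility system} (or \emph{system}) on $\Gamma$ is a finite set $X$ of pairs $(c,x)$, called \emph{incidences}, where the chord $c$ spans the point $x$. We call $x$ a \emph{witness} of $c$. Each incidence comes with a segment from $x$ to an interior point of $c$, called its \emph{sight line}. We require that
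\begin{itemize}
\item[(i)] the endpoints of the chords and the witnesses are all distinct;
\item[(ii)] the sight line of $(c,x)$ meets no chord of $X$ other than $c$;
\item[(iii)] sight lines from different witnesses are disjoint.
\end{itemize}
\end{definition}

The incidences with a given chord form a \emph{row}, ordered by their witnesses. Those with a given witness form a \emph{column}, ordered from oldest to newest. Let $\sigma(X)$ be the number of rows plus the number of columns. Every subset of a system is a system, and so is the mirror image of a system in a vertical line.

\section{Main Result}\label{sec:main}
We now state the main theorem and two corollaries. Their proofs are in Section \ref{sec:linear}. The examples show that the order of the bound is optimal and that the hypotheses are needed.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every convex curve $\gamma$ and every set $\mathcal L$ of $n\geq1$ lines,
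\[
z(\gamma,\mathcal L)\;\leq\;Cn.
\]
In particular, Conjecture \ref{conj} is true.
\end{theorem}

\begin{corollary}\label{cry:segments}
Suppose the endpoints of $n$ segments lie on a convex curve. Then at most $Cn$ crossing points of the segments lie on the boundary of their unbounded face. Hence their lower envelope has $O(n)$ vertices.
\end{corollary}

\begin{corollary}\label{cry:algebraic}
If $\gamma$ is a union of $k$ convex curves, then $z(\gamma,\mathcal L)\leq Ckn$. In particular, the zone of a real algebraic curve of bounded degree has complexity $O(n)$.
\end{corollary}

\begin{example}
Let $\mathcal L$ consist of the lines through the sides of a convex $n$-gon, and let $\gamma$ be a circle inside the polygon. Then $z(\gamma,\mathcal L)=n$.
\end{example}

\begin{example}
If the endpoints are unrestricted, then the lower envelope of $n$ segments can have $\Omega(n\alpha(n))$ vertices \cite{WS}. If lines are replaced by pseudolines that meet a circle at most twice, then the zone of the circle can have complexity $\Omega(n\alpha(n))$ \cite[Section 1]{Niv}. So any proof must use both convexity and straightness.
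\end{example}

\section{Dyadic Intervals}\label{sec:dyadic}
Fix $\theta\in[0,1)$. The \emph{dyadic intervals} are the \emph{root} $[\theta-1,\theta+1)$ and all intervals $[l,r)$ obtained from it by repeated halving. Any two are nested or disjoint. For $0\leq p<q<1$, let $D(p,q)$ be the smallest dyadic interval containing $p$ and $q$. Its length $|D(p,q)|$ exceeds $q-p$, and $p$ and $q$ lie in different halves of it.

\begin{lemma}\label{lm:random}
If $\theta$ is uniformly distributed and $\lambda>0$, then $|D(p,q)|>\lambda$ with probability at most $2(q-p)/\lambda$.
\end{lemma}
\begin{proof}
We may assume $\lambda<2$. Choose $j\geq0$ with $\lambda/2<2^{-j}\leq\lambda$. If $|D(p,q)|>\lambda$, then $(p,q]$ meets $\theta+2^{-j}\mathbb Z$. This has probability at most $2^j(q-p)$.
\end{proof}

A \emph{weight} is a measure $w$ with finitely many atoms, each of mass at least $1$, and no other mass. Its total mass is $\|w\|$. Given a weight on $[0,1)$, we call one half of each dyadic interval \emph{heavy} and the other \emph{light}, so that the heavy half has at least as much mass.

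\begin{lemma}\label{lm:light}
The sum of $\sqrt{w(Q)}$ over all light intervals $Q$ is at most $5\|w\|$.
\end{lemma}
\begin{proof}
A light interval strictly inside a dyadic interval $Q$ has mass at most $w(Q)/2$. So the light intervals with mass in $[2^k,2^{k+1})$ are disjoint, and there are at most $2^{-k}\|w\|$ of them. Finally, $\sum_{k\geq0}2^{-k}2^{(k+1)/2}<5$.
\end{proof}

Let $S\subset[0,1)$ be finite and nonempty. A \emph{fork} is a dyadic interval whose halves both meet $S$. There are $|S|-1$ forks, since they are the internal nodes of a binary tree with leaf set $S$. For a dyadic interval $J$, let $\dep(J)$ be the largest number of nested forks contained in $J$. In every fork, choose a half whose depth is at most that of the other half. These halves and the root are called \emph{heads}. Let $\hd(I)$ be the smallest head containing a dyadic interval $I$.

\begin{lemma}\label{lm:heads}
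The sum of $\dep(J)$ over all heads $J$ is less than $|S|$.
\end{lemma}
\begin{proof}
Let $J$ be a head of positive depth. Take the largest fork in $J$; it contains all other forks in $J$. Its half that is not a head has depth $\dep(J)-1$. Take the largest fork in that half, and continue. This produces $\dep(J)$ forks $\nu$ with $\hd(\nu)=J$. Different heads give different forks.
\end{proof}

\section{Visibility Systems}\label{sec:systems}
This section collects the properties of systems that we need. Section \ref{sec:order} concerns the order of endpoints and witnesses, and Section \ref{sec:sign} gives the sign condition. Section \ref{sec:exp} introduces expanding systems. In Section \ref{sec:zone}, we bound a zone in terms of a system.

\subsection{Order of endpoints}\label{sec:order}
By Definition \ref{def:system}(ii), the sight line of $(c,x)$ lies strictly below every other chord of $X$ that spans $x$, and strictly between the abscissas of that chord's endpoints.

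\begin{lemma}\label{lm:order}
Let $c$ and $d$ be chords of a system $X$ with $a_c<a_d$, and let $(c,x)\in X$.
\begin{itemize}
\item[(a)] If $d$ spans $x$, then $b_c<b_d$.
\item[(b)] If $a_d<x$, then $d$ has no witness $y$ with $x<y<b_c$.
\item[(c)] If $(d,x)\in X$, then every witness of $c$ before $x$ lies before $a_d$, and every witness of $d$ after $x$ lies after $b_c$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $z\in c$ be the end of the sight line of $(c,x)$. The chord $c$ is above $d$ at the abscissa of $a_d$, and below $d$ at $z$. So they cross at a point $v$ to the left of $z$, and $c$ stays below the line of $d$ after $v$. Hence $c$ cannot span $b_d$.

(b) Suppose $y$ exists. Then both chords span $x$ and $y$. Let $v$ and $z$ be as in (a). The end $z'\in d$ of the sight line of $(d,y)$ is below $c$, so it is to the left of $v$. The points on or above $\Gamma$ and on or below both chords form a convex set. Its boundary contains $x,y,z,z'$ in this cyclic order. So the segments $xz$ and $yz'$ meet, contrary to Definition \ref{def:system}(iii).

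(c) Both statements are instances of (b).
\end{proof}

\subsection{Sign condition}\label{sec:sign}
Let $s_c$ be the slope of a chord $c$. For $y\in\Gamma$, let $h_c(y)$ be the signed vertical distance from $y$ up to the line of $c$. Thus $h_c$ is positive exactly between its two simple roots $a_c$ and $b_c$.

\begin{lemma}\label{lm:sign}
Let $(d,y)\in X$. If chords $c$ and $k$ of $X$ span $y$ and $a_c<a_d<a_k$, then
\[
h_c(a_k)-h_d(a_k)\;>\;0.
\]
\end{lemma}
\begin{proof}
The end $z\in d$ of the sight line is below $c$ and to the right of $a_k$. The point $a_d$ is also below $c$. So the part of $d$ between $a_d$ and $z$ is below $c$, and this part passes over $a_k$.
\end{proof}

\subsection{Expanding systems}\label{sec:exp}
From now on, $M:=1000$.

\begin{definition}
Let $\varphi$ be a gauge. A system is \emph{$\varphi$-expanding} if
\[
\varphi(x')-\varphi(a_c)\;\geq\;M\bigl(\varphi(x)-\varphi(a_c)\bigr)
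\]
whenever $x<x'$ are witnesses of the same chord $c$.
\end{definition}

This property passes to subsystems.

\begin{lemma}\label{lm:dichotomy}
For every system $X$ and gauge $\varphi$, there is $X'\subset X$ with $|X'|\geq|X|/24-2\sigma(X)$ that has one of the following properties.
\begin{itemize}
\item[(L)] $\varphi(x')-\varphi(a_c)\geq2^{12}(\varphi(x)-\varphi(a_c))$ whenever $(c,x)\in X'$ and $x'$ is $b_c$ or a later witness of $c$ in $X'$.
\item[(R)] $\varphi(b_c)-\varphi(x')\geq2^{12}(\varphi(b_c)-\varphi(x))$ whenever $(c,x)\in X'$ and $x'$ is $a_c$ or an earlier witness of $c$ in $X'$.
\end{itemize}
\end{lemma}
\begin{proof}
By mirror symmetry, assume that at least half of the incidences satisfy $\varphi(x)-\varphi(a_c)\leq\varphi(b_c)-\varphi(x)$. Keep these, and then remove the oldest one from each column. Suppose $(c,x)$ remains and $(g,x)$ was removed. If $x'$ is $b_c$ or a later witness of $c$, then $x'>b_g$ by Lemma \ref{lm:order}. Therefore
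\[
\varphi(x')-\varphi(x)>\varphi(b_g)-\varphi(x)\geq\varphi(x)-\varphi(a_g)>\varphi(x)-\varphi(a_c).
\]
So $\varphi-\varphi(a_c)$ at least doubles from $x$ to $x'$. Now keep every twelfth incidence of each row, counting from the right.
\end{proof}

\subsection{From zones to systems}\label{sec:zone}
It is known that only the edges seen from below, inside the curve, could be superlinear in number; see \cite{EGPPSS} and \cite[Section 1]{Niv}. We include a proof in the form that we need.

\begin{lemma}\label{lm:zone}
Let $\Gamma$ be an arc over $\R$ with $f(\xi)/|\xi|\to\infty$ as $|\xi|\to\infty$. Let $\mathcal L$ be a set of $n\geq2$ lines. Suppose no line is vertical or tangent to $\Gamma$, no two are parallel or meet on $\Gamma$, and no three are concurrent. Then there is a system $X$ with $\sigma(X)\leq3n+1$ and
\[
z(\Gamma,\mathcal L)\;\leq\;|X|+14n+4.
\]
\end{lemma}
\begin{proof}
Every line either misses $\Gamma$ or cuts out a chord, so the zone has at most $2n+1$ cells. Choose a point $x\in\Gamma$ in each of them. For every upper edge of the cell that has points above $\Gamma$, put $(c,x)$ in $X$, where $c$ is the chord on the line of this edge. Let the sight line end at an interior point of the edge above $\Gamma$. Cells are convex and disjoint, so $X$ is a system.

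A vertex of a cell is a \emph{top} vertex if it joins two upper edges, and a \emph{bottom} vertex if it joins two lower edges. A cell has at most two other vertices, and it has at most one more edge than it has vertices. A point is a top vertex of at most one cell, and likewise for bottom vertices.

\emph{Bottom vertices.} Let $\mathcal L_x$ be the set of lines that pass below $x$ and have slope at most $t(x)$. By convexity, $\mathcal L_x$ grows as $x$ moves right. A bottom vertex of the cell of $x$ with both lines in $\mathcal L_x$ is a vertex of the upper envelope of $\mathcal L_x$. Inserting a line creates at most two new envelope vertices, so there are at most $2n$ such vertices in all. Symmetrically, there are at most $2n$ for which both slopes exceed $t(x)$. Each cell has at most one further bottom vertex.

\emph{Top vertices above $\Gamma$.} Each is the left endpoint of an edge counted in $X$, so there are at most $|X|$.

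\emph{Top vertices below $\Gamma$.} Let $v$ be one, and let $p$ be the first point of $\Gamma$ on the segment from $v$ to the chosen point of its cell. Both lines through $v$ pass above $p$. Suppose $v$ is to the left of $p$. Then $v$ lies on the \emph{left rays} of two chords, that is, on their extensions beyond their left endpoints. Let $c$ be the newer chord. We claim that $v$ is the first point where the left ray of $c$ meets the left ray of an older chord.

Indeed, suppose the left ray of an older chord $g$ crosses it between $a_c$ and $v$. The line of $c$ passes below $a_g$, so $v$ is above the line of $g$. Hence the whole segment $vp$ is above that line. But this segment lies below $\Gamma$ and passes the abscissa of $a_g$, a contradiction. Thus there are at most $n$ such vertices, and symmetrically at most $n$ with $v$ to the right of $p$.

The total is at most $|X|+6n+4(2n+1)$.
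\end{proof}

\section{Doubly Expanding Systems}\label{sec:rays}
Here we prove the linear bound when both the abscissa and the slope are expanding.

\begin{theorem}\label{thm:rays}
If a system $X$ is $\xi$-expanding and $t$-expanding, then $|X|\leq400\,\sigma(X)$.
\end{theorem}

We identify points of $\Gamma$ with their abscissas. After rescaling, all endpoints lie in $[0,1/2]$. Remove the last two incidences of each row; in the two lemmas below, $X$ denotes what remains. Let $m$ be its number of rows, and put $u_c:=s_c-t(a_c)>0$.

If $(c,x)\in X$, then $c$ had two later witnesses $x'<x''$ before the removal. So $b_c-a_c\geq M(x'-a_c)$. Since $s_c$ is the mean of $t$ over $[a_c,b_c]$, we get $u_c\geq(1-1/M)(t(x')-t(a_c))$. Hence
\begin{equation}\label{eq:ray}
b_c-a_c\geq M(x-a_c),\qquad u_c\geq(M-1)\bigl(t(x)-t(a_c)\bigr)\qquad\text{for all }(c,x)\in X.
\end{equation}

\begin{lemma}\label{lm:shrink}
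Let $(c,x),(d,y),(d,y')\in X$, where $a_c<a_d<x$ and $y<b_c<y'$. Then every chord $k$ of $X$ that spans $y$ satisfies
\[
a_k-a_d\;\leq\;(a_d-a_c)/200.
\]
\end{lemma}
\begin{proof}
We may assume $a_k>a_d$. By \eqref{eq:ray} for $(c,x)$,
\[
t(y')-t(a_d)>t(b_c)-t(x)>s_c-t(x)\geq u_c/2.
\]
So \eqref{eq:ray} for $(d,y')$ gives $u_d\geq(M-1)u_c/2$. Next, $h_c'=s_c-t\leq u_c$ to the right of $a_c$. By \eqref{eq:ray}, $h_d'\geq u_d/2$ on $[a_d,y]$. Since $c$ spans $y$, Lemma \ref{lm:sign} gives
\[
\tfrac12u_d(a_k-a_d)\leq h_d(a_k)<h_c(a_k)\leq u_c(a_k-a_c).
\]
Thus $(M-5)(a_k-a_d)\leq4(a_d-a_c)$.
\end{proof}

For an incidence $e$, let $\sF e$ and $\sB e$ be the next and the previous incidence in its row. Let $\sU e$ be the next newer incidence in its column. Each of these partial maps is injective and is undefined on at most $\sigma(X)$ incidences. Call $e$ \emph{$j$-deep} if every composition of at most $j$ of these maps is defined at $e$. The number of incidences that are not $5$-deep is at most
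\begin{equation}\label{eq:deep}
(3+3^2+\dots+3^5)\,\sigma(X)=363\,\sigma(X).
\end{equation}

For $e=(c,x)$ and $\sU e=(d,x)$, define
\[
r(e):=x-a_c,\qquad \delta(e):=a_d-a_c.
\]
By Lemma \ref{lm:order}(c) and expansion, whenever the terms are defined,
\begin{equation}\label{eq:interlace}
r(\sB e)<\delta(e)<r(e),\qquad r(\sF e)\geq Mr(e).
\end{equation}
If $\sF\sU e$ is defined, then its witness lies after $b_c$. So Lemma \ref{lm:shrink} with $y=x$ shows that
\begin{equation}\label{eq:sharp}
a_k\leq a_d+\delta(e)/200\qquad\text{for every chord $k$ of $X$ that spans $x$.}
\end{equation}

Now fix a dyadic grid, and take forks and heads with respect to the set of the $m$ left endpoints. Define
\[
\nu(e):=D(a_c,a_d),\qquad J(e):=\hd\bigl(D(a_c,x)\bigr).
\]
Then $\nu(e)$ is a fork, and $\nu(e)\subset D(a_c,x)\subset J(e)$. We say $e$ is \emph{settled} if it is $3$-deep, $|\nu(e)|\leq32\,\delta(e)$, and $a_d+\delta(e)/200\in\nu(e)$. By \eqref{eq:sharp},
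\begin{equation}\label{eq:block}
\text{if $e=(c,x)$ is settled, then no chord of $X$ spanning $x$ starts to the right of $\nu(e)$.}
\end{equation}
We say $e$ \emph{escapes} if it is settled and $b_c\notin J(e)$.

\begin{lemma}\label{lm:escape}
For every grid, at most $4m$ incidences escape.
\end{lemma}
\begin{proof}
\emph{Step 1: at most two escaping incidences have the same pair $(\nu,J)$.}
By \eqref{eq:interlace}, $\delta$ increases along a row, and $\delta(\sF^2e)>M\delta(e)$. So at most two of them lie in one row.

Suppose that $e=(c,x)$ and $\tilde e=(g,y)$ are two of them with $a_c<a_g$. Both left endpoints are in the left half of $\nu$, and both witnesses are to the right of that half. Both witnesses are in $J$, and both chords end beyond $J$. So both chords span both witnesses. Let $y'$ be the witness of $\sF^2\tilde e$.

\textbf{(Case 1.)} Suppose $y'>b_c$. Apply Lemma \ref{lm:shrink} to $(c,x),(g,y),(g,y')$ and the chord of $\sU\tilde e$. We get $\delta(\tilde e)\leq(a_g-a_c)/200<|\nu|/200$. So $\tilde e$ is not settled, a contradiction.

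\textbf{(Case 2.)} Suppose $y'<b_c$. By Lemma \ref{lm:order}(b), $y'\leq x$. The chord $k$ of $\sU\sF^2\tilde e$ spans $x$, because $a_k<y'\leq x<b_g<b_k$. But
\[
a_k-a_g=\delta(\sF^2\tilde e)>M\delta(\tilde e)>|\nu|,
\]
which contradicts \eqref{eq:block} for $e$.

\emph{Step 2: at most $2m$ pairs $(\nu,J)$ occur.}
There are fewer than $m$ pairs with $J=\hd(\nu)$. For any other pair, let $H$ be the largest head with $\nu\subset H\subsetneq J$. Then $H$ determines $J$, which is the smallest head strictly containing $H$.

Let $e=(c,x)$ and $\tilde e=(g,y)$ be escaping incidences with the same $H$. We have $x\notin H$, since otherwise $J(e)\subset H$. So $x$ is in $J$ and to the right of $H$. The chord $g$ starts in $H$ and ends beyond $J$, so it spans $x$. By \eqref{eq:block}, $\nu(\tilde e)$ does not lie to the right of $\nu(e)$. The same holds with $e$ and $\tilde e$ exchanged, so the two forks are nested. Hence at most $\dep(H)$ pairs belong to $H$, and Lemma \ref{lm:heads} completes the count.
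\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:rays}}]
Choose the grid at random. By Lemma \ref{lm:random}, a $3$-deep incidence fails to be settled with probability at most $1/16+1/100$. Here we use that $a_d+\delta/200\in\nu$ whenever $|D(a_d,a_d+\delta/200)|\leq\delta$.

Let $e=(c,x)$ be $5$-deep, with $\sU e=(d,x)$ and $\delta=\delta(e)$. Put
\[
e_1=(c,x_1):=\sB^2e,\qquad e_2=(d,x_2):=\sB\sU e.
\]
Both are $3$-deep. By \eqref{eq:interlace} and \eqref{eq:sharp},
\[
r(e_1)<\delta/M,\qquad r(e_2)<\delta(\sU e)\leq\delta/200.
\]
So with probability at least $1-3(1/16+1/100)-2/100>1/2$, the incidences $e,e_1,e_2$ are settled, and both $D(a_c,x_1)$ and $D(a_d,x_2)$ have length at most $\delta$.

Suppose this happens. Then these two intervals lie in the left and right halves of $\nu(e)$, respectively. One of the halves is a head, so $J(e_i)\subset\nu(e)$ for some $i\in\{1,2\}$. By \eqref{eq:ray}, $b_d>b_c\geq a_c+M\delta$. So both chords end beyond $\nu(e)$, and $e_i$ escapes.

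The maps $e\mapsto e_1$ and $e\mapsto e_2$ are injective. Thus the expected number of escaping incidences is at least a quarter of the number of $5$-deep ones. By Lemma \ref{lm:escape}, at most $16m$ incidences are $5$-deep. Adding \eqref{eq:deep} and the incidences removed at the start, we see that the original system has at most $(16+363+2)\sigma$ incidences, where $\sigma$ counts its rows and columns.
\end{proof}

\section{Linear Complexity}\label{sec:linear}
By Lemma \ref{lm:zone}, the main task is to prove the following statement.

\begin{theorem}\label{thm:systems}
Every system $X$ satisfies $|X|\leq10^{14}\,\sigma(X)$.
\end{theorem}

Lemma \ref{lm:dichotomy} may return (L) for one gauge and (R) for another, so Theorem \ref{thm:rays} does not apply directly. The key step is Lemma \ref{lm:pole}. It shows that in case (R), the gauge values along the rows of a dense subsystem approach one common value, which we can then send to infinity. For this, the chords must extend far beyond their witnesses in the following sense.

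\begin{definition}
For $(c,x)\in X$, let $\rho(c,x)\geq1$ be the number of chords of $X$ that start in $[a_c,x]$. A \emph{weighted system of order $\kappa$} is a nonempty system $X$ with a weight $w$ on $\Gamma$ such that
\[
w([x,b_c])\;\geq\;\rho(c,x)^\kappa\qquad\text{for all }(c,x)\in X.
\]
Its \emph{density} is $|X|/(\sigma(X)+\|w\|)$.
\end{definition}

The inequality passes to subsystems, since $\rho$ can only decrease.

\begin{lemma}\label{lm:weight}
Suppose $|X|\geq\Lambda\sigma(X)>0$, where $\Lambda\geq10^4$. Then $X$ or its mirror image has a subsystem that, with a suitable weight, has order $8$ and density at least $\Lambda/72-47$.
\end{lemma}
\begin{proof}
Write $\sigma=\sigma(X)$. Let $w$ put unit mass at each of the $W\leq2\sigma$ endpoints and witnesses. Take a gauge $\varphi$ that equals $i$ at the $i$-th of these points. Apply Lemma \ref{lm:dichotomy}; after a reflection, we may assume (L). For an incidence $(c,x)$ of the resulting subsystem, put
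\[
r=\varphi(x)-\varphi(a_c),\qquad \ell=\varphi(b_c)-\varphi(a_c).
\]
Then $\rho(c,x)\leq r\leq2^{-12}\ell$ and $w([x,b_c])\geq\ell/2$. So we may keep all incidences with $\ell\geq2r^8$.

We count the other incidences, apart from the last one of each row. Such an incidence has \emph{type} $(j,k)$ if $2^j\leq r<2^{j+1}$ and $2^k\leq\ell<2^{k+1}$. Here $0\leq k\leq8j+8$. By (L), two incidences $(c,x)$ and $(d,y)$ of the same type lie in different rows. Suppose $0<\varphi(a_d)-\varphi(a_c)<2^j$, and let $y'$ be the next witness of $d$. Then $a_d<x$, and (L) gives
\[
2^{j+12}\;\leq\;\varphi(y')-\varphi(a_c)\;<\;2^j+2^{k-11}\;<\;2^k.
\]
So $x<y'<b_c$, contrary to Lemma \ref{lm:order}(b).

Thus the left endpoints of one type are at least $2^j$ apart in the gauge $\varphi$, and the type occurs at most $2W/2^j$ times. Summing over the types gives at most $2W\sum_{j\geq0}(8j+9)2^{-j}=68W$. Hence we keep at least $|X|/24-139\sigma$ incidences, while $\sigma+W\leq3\sigma$.
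\end{proof}

\begin{lemma}\label{lm:pole}
Let $(X,w)$ have order $\kappa\geq2$ and density $\Lambda>2000$, and let $\varphi$ be a gauge. Then there is a weighted system $(X',w')$ with $X'\subset X$, of order $\kappa/2$ and density at least $\Lambda/1000-2$, that has one of the following properties.
\begin{itemize}
\item[(a)] $X'$ is $\varphi$-expanding.
\item[(b)] There is $p\in\R$ such that $\varphi<p$ at all endpoints of chords of $X'$ and at all atoms of $w'$, and
\begin{equation}\label{eq:pole}
p-\varphi(x)\;\geq\;M\bigl(p-\varphi(x')\bigr)
\end{equation}
whenever $x<x'$ are witnesses of the same chord in $X'$.
\end{itemize}
In case (b), $X'$ is expanding for the gauge $1/(p-\varphi)$ on the subarc where $\varphi<p$.
\end{lemma}
\begin{proof}
The last statement follows from \eqref{eq:pole}, because $1/(p-\varphi)$ is positive at $a_c$.

Write $\sigma=\sigma(X)$, $W=\|w\|$ and $T=\sigma+W$. Apply Lemma \ref{lm:dichotomy}. In case (L) we obtain (a) with $w'=w$, so assume (R). We identify points of $\Gamma$ with their gauge values, rescaled so that all endpoints and atoms lie in $[0,1)$. For $e=(c,x)$, put
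\[
\lambda(e):=b_c-x,\qquad N(e):=D(x,b_c).
\]
By Lemma \ref{lm:random}, there is a grid for which at least half of the incidences satisfy
\begin{equation}\label{eq:good}
|N(e)|\leq4\lambda(e).
\end{equation}
Let $Y$ be the set of these incidences, so that $|Y|\geq|X|/48-T$.

A \emph{path} is an infinite chain of dyadic intervals that begins at the root or at a light interval, called its \emph{top}, and always continues into the heavy half. The paths partition the dyadic intervals. For a path $\pi$, let $Y_\pi$ consist of all $e\in Y$ with $N(e)\in\pi$. Let $p_\pi$ be the common point of the closures of the intervals of $\pi$. If a dyadic interval is not on $\pi$ but contains an interval of $\pi$, then it strictly contains the top of $\pi$.

\emph{Step 1: rows of the classes.}
Call $e\in Y_\pi$ \emph{initial} if it is first in its row of $Y_\pi$. Suppose $e=(c,x)$ is initial but has a previous incidence $(c,x_0)$ in $Y$. Let $Q$ be the top of $\pi$. The interval $N(c,x_0)$ contains $N(e)$ and is not on $\pi$, so it strictly contains $Q$. Hence $Q$ is light and contains $[x,b_c]$, while $x_0$ and $a_c$ lie to its left.

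Among all such incidences with the same $Q$, let $(c,x)$ have the oldest chord. All their chords start in $[a_c,x]$, so their number is at most $\rho(c,x)\leq\sqrt{w(Q)}$. By Lemma \ref{lm:light}, there are at most $\sigma+5W$ initial incidences in total.

\emph{Step 2: columns of the classes.}
Suppose $(c,x)$ is newest in its column of $Y_\pi$, but $Y$ has a newer incidence $(d,x)$. Since $b_d>b_c$, the interval $N(d,x)$ contains $N(c,x)$. It is not on $\pi$, so it contains the top $Q$ of $\pi$. By (R) and \eqref{eq:good}, $x-a_d>|N(d,x)|$. So $a_d$ is to the left of $Q$. By Lemma \ref{lm:order}(c), so is every earlier witness of $c$. Therefore $(c,x)$ is initial. Together with Step 1, this gives
\begin{equation}\label{eq:sizes}
\sum_\pi\sigma(Y_\pi)\;\leq\;\sigma+2(\sigma+5W)\;\leq\;10T.
\end{equation}

\emph{Step 3: the common value.}
From $Y_\pi$, remove the last two incidences of each row, and then the newest remaining incidence of each column. Call the result $Z_\pi$. We have removed at most $2\sigma(Y_\pi)$ incidences.

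If $e=(c,x)\in Y_\pi$ has a later incidence $e'$ in its row of $Y_\pi$, then
\[
|p_\pi-b_c|\leq|N(e')|\leq4\lambda(e')\leq2^{-10}\lambda(e).
\]
So $\lambda(e)/2\leq p_\pi-x\leq2\lambda(e)$. By (R), the inequality \eqref{eq:pole} holds on $Z_\pi$ with $p=p_\pi$.

Moreover, for $(c,x)\in Z_\pi$ there is a newer $(d,x)\in Y_\pi$ with two later incidences in its row of $Y_\pi$. The witness $x'$ of the first of these satisfies $x'<p_\pi$, by the previous paragraph. By Lemma \ref{lm:order}(c), $b_c<x'<p_\pi$.

\emph{Step 4: the new weights.}
Let $\mathcal H_\pi$ be the set of light left halves of intervals of $\pi$. For every $H\in\mathcal H_\pi$, place mass $\sqrt{w(H)}$ at each endpoint of $H$. Keep only the mass that lies in $[x,b_c]$ for some $(c,x)\in Z_\pi$. This is a weight $w_\pi$, and $\sum_\pi\|w_\pi\|\leq10W$ by Lemma \ref{lm:light}.

Let $e=(c,x)\in Z_\pi$. The interval $[x,b_c]$ lies in $N(e)$ and strictly to the left of $p_\pi$. So it is covered by members of $\mathcal H_\pi$ strictly inside $N(e)$. By minimality of $N(e)$, none of them contains both $x$ and $b_c$. Hence each one that meets $[x,b_c]$ has an endpoint in $[x,b_c]$. Summing over these $H$, we get
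\[
w_\pi([x,b_c])\;\geq\;\sum_H\sqrt{w(H)}\;\geq\;\sqrt{w([x,b_c])}.
\]
So every nonempty $(Z_\pi,w_\pi)$ has order $\kappa/2$ and satisfies (b). Finally, \eqref{eq:sizes} gives
\[
\sum_\pi|Z_\pi|\geq(\Lambda/48-21)T,\qquad\sum_\pi\bigl(\sigma(Z_\pi)+\|w_\pi\|\bigr)\leq20T.
\]
Thus one of these systems has density at least $\Lambda/1000-2$.
\end{proof}

\begin{lemma}\label{lm:charts}
Let $p,q\in\R$.
\begin{itemize}
\item[(a)] The map $(\xi,\eta)\mapsto\bigl(\frac1{p-\xi},\frac\eta{p-\xi}\bigr)$ takes the part of $\Gamma$ where $\xi<p$ to an arc with slope $\eta+t(p-\xi)$.
\item[(b)] The map $(\xi,\eta)\mapsto(q\xi-\eta,\xi)$ takes the part of $\Gamma$ where $t<q$ to an arc with slope $1/(q-t)$.
\end{itemize}
Both maps preserve the order along these subarcs, and they take systems on them to systems.
\end{lemma}
\begin{proof}
In both cases the new abscissa has positive derivative with respect to $\xi$, and differentiation gives the stated slopes. They are strictly increasing: in (a), the increment of the slope is $\int(p-\xi)\,dt$. The first map is projective and is defined on the half-plane $\xi<p$, and the second is affine. So both are injective and take chords and sight lines to segments.
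\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:systems}}]
Suppose the bound fails. By Lemma \ref{lm:weight}, there is a weighted system of order $8$ and density greater than $1.3\cdot10^{12}$. We apply Lemma \ref{lm:pole} at most three times, so the density stays above $1200$. After each change of coordinates, we again write $\xi,\eta,t$ for the abscissa, ordinate and slope.

First apply Lemma \ref{lm:pole} to $\xi$. In case (b), change coordinates by Lemma \ref{lm:charts}(a). In both cases we obtain a $\xi$-expanding system of order $4$.

Next apply Lemma \ref{lm:pole} to $t$. Case (a) contradicts Theorem \ref{thm:rays}. In case (b), change coordinates by Lemma \ref{lm:charts}(b). The old abscissa becomes the ordinate. So we obtain a system of order $2$ that is $t$-expanding and $\eta$-expanding, on an arc with $t>0$.

Finally apply Lemma \ref{lm:pole} to the new $\xi$. Again case (a) contradicts Theorem \ref{thm:rays}, so case (b) holds for some $p$. Put $\tau:=\eta+t(p-\xi)$. Let $x_1<x_2<x_3<x_4$ be witnesses of a chord $c$. Since only differences of gauge values matter, we may assume $\eta(a_c)=0$. By \eqref{eq:pole}, $\xi(x_2)-\xi(x_1)\geq(p-\xi(x_1))/2$. So convexity gives
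\[
\eta(x_2)\;\geq\;\eta(x_1)+t(x_1)\bigl(\xi(x_2)-\xi(x_1)\bigr)\;\geq\;\tau(x_1)/2.
\]
It follows that
\[
\tau(x_4)\;\geq\;\eta(x_4)\;\geq\;M^2\eta(x_2)\;\geq\;M\tau(x_1).
\]
Also $\tau(a_c)>0$. Hence, keeping the first, fourth, seventh, \dots\ incidence of each row, we obtain a $\tau$-expanding system $X'$ with $|X'|>400\,\sigma(X')$. It is also expanding for $1/(p-\xi)$. By Lemma \ref{lm:charts}(a), these two gauges are the slope and the abscissa of an arc. This contradicts Theorem \ref{thm:rays}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
We may assume $n\geq2$. Choose a point of $\gamma$ in each cell of the zone, and a supporting line of $\gamma$ at each chosen point. Rotate the plane so that none of these supporting lines is vertical.

Consider the points at which $\gamma$ lies on or above the supporting line. The maximum of the corresponding affine functions is a convex function whose graph passes through these points. Convolve it with a narrow smooth probability density, and add $\varepsilon\xi^2$ for a small $\varepsilon>0$. Since cells are open, the resulting arc $\Gamma$ still meets all their cells.

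A sufficiently small perturbation of the lines destroys none of these cells or their edges, and the cells still meet $\Gamma$. So we may assume the hypotheses of Lemma \ref{lm:zone}. By that lemma and Theorem \ref{thm:systems}, these cells have at most $10^{14}(3n+1)+14n+4$ edges. The remaining chosen points are treated in the same way after a half-turn.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cry:segments}}]
Let $K$ be the convex hull of the endpoints, all of which lie on $\partial K$. Segments contained in $\partial K$ have no crossings, and we discard them. The line through any other segment meets $K$ exactly in that segment. Let $\mathcal L$ be the set of these lines.

A point of the unbounded face inside $K$ can be joined to $\partial K$ by a path in $K$ that avoids the segments. This path stays in one cell of $\mathcal L$. So every crossing on the boundary of the unbounded face is a vertex of a cell in the zone of $\partial K$, and Theorem \ref{thm:main} applies. Every vertex of the lower envelope is such a crossing or occurs at the abscissa of an endpoint.
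\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cry:algebraic}}]
The first statement follows by summing Theorem \ref{thm:main} over the $k$ curves. For the second, line components are already convex. Cut the other components at singular points, inflection points and points with a vertical tangent. This leaves a number of points and convex curves that is bounded in terms of the degree.
\end{proof}

\section{Discussion}\label{sec:dis}
We have not tried to optimize the constant in Theorem \ref{thm:main}, and it is very large. For the zone of a line, the sharp constant is known \cite{BEPY}. It would be interesting to find it for convex curves, and to decide whether a circle is the worst case.

Nivasch \cite{Niv} proposed to deduce Conjecture \ref{conj} from a purely combinatorial statement: every superlinear family of Davenport--Schinzel sequences of order $3$ eventually contains all Hart--Sharir sequences. Our proof does not use this statement and does not decide it.

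Finally, the zone of a convex surface in an arrangement of $n$ hyperplanes in $\R^d$ has complexity $O(n^{d-1}\log n)$ \cite{APS}. Theorem \ref{thm:main} suggests asking whether the true order is $n^{d-1}$. Our argument relies on the linear order of the points of a curve, and it does not extend directly to $d\geq3$.

\begin{thebibliography}{99}
\bibitem{APS} B.~Aronov, M.~Pellegrini, and M.~Sharir, \emph{On the zone of a surface in a hyperplane arrangement}, Discrete Comput. Geom., 9 (1993), pp.~177--186.

\bibitem{Arora} S.~Arora, \emph{Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems}, J. ACM, 45 (1998), pp.~753--782.

\bibitem{BF} M.~A. Bender and M.~Farach-Colton, \emph{The level ancestor problem simplified}, Theoret. Comput. Sci., 321 (2004), pp.~5--12.

\bibitem{BEPY} M.~Bern, D.~Eppstein, P.~Plassmann, and F.~Yao, \emph{Horizon theorems for lines and polygons}, in Discrete and Computational Geometry, DIMACS Ser. Discrete Math. Theoret. Comput. Sci. 6, AMS, 1991, pp.~45--66.

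\bibitem{CGL} B.~Chazelle, L.~J. Guibas, and D.~T. Lee, \emph{The power of geometric duality}, BIT, 25 (1985), pp.~76--90.

\bibitem{EGPPSS} H.~Edelsbrunner, L.~Guibas, J.~Pach, R.~Pollack, R.~Seidel, and M.~Sharir, \emph{Arrangements of curves in the plane: topology, combinatorics, and algorithms}, Theoret. Comput. Sci., 92 (1992), pp.~319--336.

\bibitem{EOS} H.~Edelsbrunner, J.~O'Rourke, and R.~Seidel, \emph{Constructing arrangements of lines and hyperplanes with applications}, SIAM J. Comput., 15 (1986), pp.~341--363.

\bibitem{HS} S.~Hart and M.~Sharir, \emph{Nonlinearity of Davenport--Schinzel sequences and of generalized path compression schemes}, Combinatorica, 6 (1986), pp.~151--177.

\bibitem{Niv} G.~Nivasch, \emph{On the zone of a circle in an arrangement of lines}, arXiv:1503.03462; extended abstract in Electron. Notes Discrete Math., 49 (2015), pp.~221--231.

\bibitem{SA} M.~Sharir and P.~K. Agarwal, \emph{Davenport--Schinzel Sequences and Their Geometric Applications}, Cambridge University Press, 1995.

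\bibitem{ST} D.~D. Sleator and R.~E. Tarjan, \emph{A data structure for dynamic trees}, J. Comput. System Sci., 26 (1983), pp.~362--391.

\bibitem{TZ} X.~Tang and Z.~Zhang, \emph{Multistability of reaction networks with one-dimensional stoichiometric subspaces}, arXiv:2012.15437, 2020.

\bibitem{WS} A.~Wiernik and M.~Sharir, \emph{Planar realizations of nonlinear Davenport--Schinzel sequences by segments}, Discrete Comput. Geom., 3 (1988), pp.~15--47.
\end{thebibliography}

\end{document}
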